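\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\rp}{\mathbb{RP}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\title{Infinitely many special Lagrangian spheres in the quintic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every quintic threefold near the Fermat quintic, apart from those on one real hypersurface, contains infinitely many immersed special Lagrangian $3$-spheres for its Ricci-flat metric. They lie in infinitely many homology classes, their number grows at least exponentially with the volume, and their phases are dense in an interval. The proof is a connected sum construction whose estimates do not depend on the number of summands, because the size of each neck is determined by cohomology. The same method gives a Calabi--Yau threefold with holonomy $SU(3)$ containing infinitely many embedded special Lagrangian rational homology spheres.
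\end{abstract}

\maketitle

\section{Introduction}

Special Lagrangian submanifolds were introduced by Harvey and Lawson \cite{HL} as a class of volume minimisers in Calabi--Yau manifolds. McLean \cite{McL} showed that a compact one, $P$, moves in a smooth family of dimension $b^1(P)$. Special Lagrangian rational homology spheres are therefore rigid, and Joyce \cite{Jcount} proposed to count them in each homology class of a Calabi--Yau threefold. The conjectures of Thomas--Yau \cite{TY} and Joyce \cite{Jconj} relate them to stable objects of the Fukaya category, and suggest that there should often be infinitely many. On K3 surfaces, infinite families can be found and counted by hyperk\"ahler rotation \cite{AFL}.

When the holonomy is $SU(3)$, rigid examples have been obtained as real loci \cite{BDLR}, as connected sums \cite{But,Lee,JV}, as vanishing cycles \cite{HS}, and from paths in the base of a collapsing K3 fibration \cite{CL}. Some of these constructions give more and more examples as a parameter degenerates. However, the admissible range of the parameter depends on the example, so they give only finitely many for any one metric. This leaves open whether a compact Calabi--Yau threefold with holonomy $SU(3)$ can contain infinitely many rigid special Lagrangians. We know of no earlier example, embedded or immersed. We show that this happens for an open set of quintic threefolds, and that the special Lagrangians can be taken to be spheres.

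Our gluing data consist of a few special Lagrangians $L_i$ of equal phase that meet transversely, together with a tree $T$. The tree prescribes how to join copies of the $L_i$ by Lawlor necks. For a fixed $T$, Joyce \cite[\S 9]{JV} gives a condition on the periods of a nearby Calabi--Yau structure under which the connected sum can be made special Lagrangian. Our theorem \ref{gluethm} says that one Calabi--Yau structure can serve for infinitely many trees at once. The difficulty is that the linearised equation has a small eigenvalue for each neck, and these tend to zero as the tree grows.

We deal with this in a way that resembles an idea of Nordstr\"om \cite{Nor}, who studied compact $G_2$-manifolds glued along a cylindrical neck. He treats the neck length as a cohomological coordinate. Changing it shifts the class of the glued $3$-form by a Mayer--Vietoris coboundary \cite[Proposition 3.2]{Nor}, and a Hodge theory gluing theorem \cite[Theorem 3.1]{Nor} accounts for all other directions by harmonic forms on the two halves. Here too the size of each neck is read off from a period. The matching Hodge theory statement, theorem \ref{hodgethm}, bounds a $1$-form $\alpha$ on the connected sum in terms of $d\alpha$, $d{*}\alpha$ and the classes of $*\alpha$ on the necks. In the non-linear problem, Stokes' theorem expresses the last of these through a period and an integral over the neck itself. Errors made in one part of the tree therefore do not accumulate in another.

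Gluing arbitrarily many pieces with uniform estimates goes back at least to Kapouleas' work on constant mean curvature surfaces \cite{Kap}. Our results also agree with predictions from the quiver description of bound states of branes \cite{Den}. For wild quivers, stable representations supported on trees \cite{Wei} are exponentially numerous (see also \cite{GLMMN}), and the phases of stable objects can be dense in an arc \cite{DHKK}. We make no claim about signed counts or Floer theory.

We do not show that our spheres are embedded, and we expect that most of them are not. However, a simpler form of the argument, with a cylinder in place of the tree, gives infinitely many embedded copies of $\rp^3\#\rp^3$ in a Borcea--Voisin threefold. Earlier perturbation results near an orbifold limit, which treat finitely many homology classes at a time, include those of Goldstein \cite{Gol} for special Lagrangian tori and of Dwivedi, Platt and Walpuski \cite{DPW} for associative copies of $\rp^3\#\rp^3$.

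Section \ref{setupsec} describes the gluing construction and states the results. Section \ref{toposec} contains the period computation and the Hodge theory, which are combined in section \ref{pertsec} to prove the gluing theorem. The quintic is treated in section \ref{quinticsec}, and the embedded examples in section \ref{bvsec}.

\section{Setup}
\label{setupsec}

\subsection{Preliminaries}

A \emph{Calabi--Yau structure} on a $6$-manifold $X$ is a pair of closed forms $(\omega,\Omega)$ that is pointwise equivalent to the standard K\"ahler form and holomorphic volume form of $\bbc^3$. It determines a complex structure $J$ and a Ricci-flat metric $g$, with $\omega=g(J\cdot,\cdot)$. If $X$ is compact and simply connected then the holonomy of $g$ is $SU(3)$.

An immersion $\iota:P\to X$ of an oriented $3$-manifold is \emph{special Lagrangian of phase $\theta$} if
\[ \iota^*\omega=0,\qquad \iota^*\im(e^{-i\theta}\Omega)=0,\qquad \iota^*\re(e^{-i\theta}\Omega)>0 . \]
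For closed $P$ we then have $\int_P\iota^*\Omega=e^{i\theta}\,\mathrm{Vol}(P)$. Special Lagrangians are minimal, and hence real analytic. Each component of the fixed set of an antiholomorphic isometric involution is special Lagrangian.

\begin{thm}[{\cite{McL}, \cite[\S 8.4]{Jbook}}]
\label{mcleanthm}
A special Lagrangian immersion of a closed connected $3$-manifold with $b^1=0$ is rigid. Under a small smooth variation of the Calabi--Yau structure it extends to a smooth family of special Lagrangian immersions, with varying phase.
\end{thm}

For angles $\phi_1,\phi_2,\phi_3\in(0,\pi)$ with sum $\pi$, consider the transverse special Lagrangian planes
\begin{equation}
\label{planeseq}
\Pi_-=\bbr^3,\qquad \Pi_+=\diag(e^{i\phi_1},e^{i\phi_2},e^{i\phi_3})\,\bbr^3 .
\end{equation}

\begin{thm}[{Lawlor \cite{Law}; see \cite[\S 6.4]{JV}}]
\label{lawlorthm}
There is an embedded special Lagrangian of phase $0$ in $\bbc^3$, depending smoothly on the angles, of the form
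\[ N=\{(z_1(y)x_1,\,z_2(y)x_2,\,z_3(y)x_3) : y\in\bbr,\ x\in S^2\} . \]
Here $z_j(y)\ne0$, and $\arg z_j(y)$ increases from $0$ to $\phi_j$, with value $\phi_j/2$ at $y=0$. The ends $y\to\pm\infty$ of $N$ are graphs over $\Pi_\pm$ of normal vector fields $\nu_\pm$ with $|\nabla^k\nu_\pm|=O(r^{-2-k})$.
\end{thm}

We call the sphere $\{y=0\}$ the \emph{waist} of $N$. It bounds the solid ellipsoid $D=\{(z_j(0)x_j):|x|\le1\}$, which we orient by the coordinates $x$. The form $dz_1\wedge dz_2\wedge dz_3$ restricts to $i$ times the volume form of $D$. We scale $N$ so that $D$ has volume $1$.

\subsection{Gluing construction}
\label{constrsub}

Let $(\omega_0,\Omega_0)$ be a Calabi--Yau structure on a compact manifold $X$.

\begin{defn}
A \emph{configuration} consists of finitely many special Lagrangian immersions $L_i\to X$ of phase $0$, with $L_i$ closed and connected and $b^1(L_i)=0$, and finitely many junctions. A \emph{junction} from $L_i$ to $L_j$ is a pair of points $y_-\in L_i$, $y_+\in L_j$ with the same image $p$, such that some identification of $(T_pX,\omega_0,\Omega_0)$ with $\bbc^3$ takes the tangent planes at $y_\pm$ to a pair $\Pi_\pm$ as in \eqref{planeseq}.
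\end{defn}

\begin{defn}
A \emph{gluing tree} is a finite directed tree $T$ with labels as follows. Each vertex $v$ carries a copy $L_v$ of one of the $L_i$. Each edge from $v$ to $v'$ carries a junction from $L_v$ to $L_{v'}$. Distinct edges at $v$ must use distinct points of $L_v$.
\end{defn}

At each junction choose smooth coordinates $z$, on a ball $|z|<r_0$ centred at $p$, which induce the given identification of $T_pX$ and in which the two sheets are exactly $\Pi_\pm$. We take $r_0\le1$ so small that the discs around distinct junction points of each $L_i$ are disjoint.

Fix $K\ge1$. Given a gluing tree $T$ and a small $t>0$, choose a size $t_e$ for each edge with
\begin{equation}
\label{sizeeq}
K^{-1}t^3\le t_e^3\le Kt^3 ,
\end{equation}
and put $R=t^{3/4}$. For $r\ge R$ the rescaled neck $t_eN$ consists of the graphs of two vector fields whose $k$-th derivatives are $O(t^3r^{-2-k})$. Multiply them by a fixed cut-off function of $r/R$, equal to $1$ for $r\le R$ and to $0$ for $r\ge2R$. Use the resulting copy of $\bbr\times S^2$ to replace the two discs of the junction. Doing this for every edge produces an immersion
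\[ \iota_T:P_T\to X \]
of the oriented connected sum $P_T$ of the $L_v$. Note that $b^1(P_T)=0$.

Let $T_e$ be the component of $T\setminus e$ that contains the tail of $e$. The waist $\Sigma_e$ of the neck of $e$ separates $P_T$, and we write $P_e$ for the side that corresponds to $T_e$.

\subsection{Statement of results}

Let $(\omega,\Omega)$ be a Calabi--Yau structure close to $(\omega_0,\Omega_0)$. For a subtree $T'\subseteq T$ let $Z(T')=\sum_{v\in T'}\int_{L_v}\Omega$. Define the \emph{phase} of $T$ and the \emph{flux} of an edge $e$ by
\begin{equation}
\label{fluxeq}
\theta=\arg Z(T),\qquad \Phi_e=\im\bigl(e^{-i\theta}Z(T_e)\bigr) .
\end{equation}
These depend only on the cohomology class of $\Omega$.

\begin{thm}
\label{gluethm}
Given a configuration and $K\ge1$, there is a $t_0>0$ with the following property. Let $0<t<t_0$, let $(\omega,\Omega)$ be a Calabi--Yau structure within $Kt^3$ of $(\omega_0,\Omega_0)$ in $C^3$, and let $T$ be any gluing tree such that
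\[ K^{-1}t^3\le\Phi_e\le Kt^3\quad\text{for every edge }e . \]
Then $\iota_T$, formed with $t_e=\Phi_e^{1/3}$, can be perturbed to an immersion that is special Lagrangian of phase $\theta$ for $(\omega,\Omega)$. The number $t_0$ can be chosen uniformly when $(\omega_0,\Omega_0)$ and the configuration vary in a compact smooth family.
\end{thm}

The point is that $t_0$ does not depend on $T$. For our main application, give each smooth quintic threefold its Ricci-flat K\"ahler metric in the hyperplane class. Call an immersion \emph{generically injective} if its multiple points form a nowhere dense set.

\begin{thm}
\label{quinticthm}
There are a neighbourhood $U$ of the Fermat polynomial in the space of quintic polynomials, and a smooth real hypersurface $W\subset U$, with the following property. Each quintic $X$ defined by a point of $U\setminus W$ has linearly independent classes $a,b\in H_3(X;\bbz)$ such that, whenever
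\[ m\ge3\text{ is odd and }\ n\le m\le\tfrac54n , \]
the class $ma+nb$ is represented by at least $2^{m-3}$ generically injective special Lagrangian immersions $S^3\to X$ with distinct images. The periods of $\Omega$ on $a$ and $b$ have different arguments.
\end{thm}

These spheres have volume $|m\int_a\Omega+n\int_b\Omega|$. So for some $c>0$ and all large $V$, there are at least $e^{cV}$ special Lagrangian spheres of volume at most $V$ in $X$. Since the ratios $m/n$ are dense in $[1,\frac54]$, their phases are dense in an interval.

\begin{thm}
\label{bvthm}
There is a compact simply connected Calabi--Yau threefold which contains, for every primitive vector $\gamma$ of the lattice $\bbz[i]$, an embedded special Lagrangian $\rp^3\#\rp^3$ of phase $\arg\gamma$. These represent distinct homology classes.
\end{thm}

\section{Gluing and topology}
\label{toposec}

Until the end of section \ref{pertsec}, constants $C$ and those implicit in $O(\cdot)$ do not depend on $T$ or $t$.

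\subsection{Gluing and cohomology}

Suppose that $(\omega,\Omega)$ is within $Kt^3$ of $(\omega_0,\Omega_0)$. Each period $\int_{L_i}\Omega$ then has argument $O(t^3)$, so $\theta=O(t^3)$ for every tree. The next formula is our analogue of \cite[Proposition 3.2]{Nor}.

\begin{prop}
\label{periodprop}
For all sizes satisfying \eqref{sizeeq} and each edge $e$,
\[ \int_{P_e}\iota_T^*\im(e^{-i\theta}\Omega)=\Phi_e-t_e^3+O(t^4) . \]
\end{prop}

\begin{proof}
Close up $P_e$ with the ellipsoid $t_eD$. Shrinking the arguments of the $z_j(y)$ to $0$ deforms $\{y\le0\}\cup D$ onto $\Pi_-$, so the orientations fit and $P_e\cup t_eD$ is a cycle. It differs from $\sum_{v\in T_e}L_v$ by cycles contained in the coordinate balls, so the two are homologous. The integral of $\im(e^{-i\theta}\Omega)$ over $P_e\cup t_eD$ is therefore exactly $\Phi_e$. On $t_eD$ the form $e^{-i\theta}\Omega$ differs from $dz_1\wedge dz_2\wedge dz_3$ by $O(t)$, so $t_eD$ contributes $t_e^3+O(t^4)$.
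\end{proof}

Although $P_e$ may contain arbitrarily many summands, the error term comes from a single neck.

\subsection{Weighted norms}

We set these up in a way that also covers section \ref{bvsec}. Let $\iota:P\to X$ be an immersion of a closed connected oriented $3$-manifold with $b^1(P)=0$, and give $P$ the metric induced by $g_0$. Let $0<t\le1$ and let $\rho:P\to[t,1]$ be a function. Suppose we are also given a collection of embedded spheres $\Sigma\subset P$, each bounding a chosen domain $P_\Sigma$.

\begin{defn}
These data have \emph{geometry bounded by $\Lambda$} if the following hold.
\begin{enumerate}
\item For each $x\in P$, after rescaling $g_0$ by $\rho(x)^{-2}$, the injectivity radius of $P$ at $x$ is at least $1/\Lambda$. On the ball $B_x$ of that radius, the second fundamental form and its first three derivatives are bounded by $\Lambda$, and $\frac12\le\rho/\rho(x)\le2$.
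\item Each $\Sigma$ has area at most $\Lambda t^2$, and $\rho\le\Lambda t$ on $\Sigma$.
\end{enumerate}
\end{defn}

For a form $\xi$ on $P$ let
\[ |\xi|_{k,x}=\sum_{j\le k}\rho(x)^j\sup_{B_x}|\nabla^j\xi|+\rho(x)^{k+1/2}[\nabla^k\xi]_{C^{1/2}(B_x)} . \]
Let $\mathcal X$ be the space of $1$-forms of class $C^{1,1/2}$. Let $\mathcal Y$ be the space of pairs $(\beta,\chi)$ of class $C^{0,1/2}$, where $\beta$ is a weakly closed $2$-form and $\chi$ is a $3$-form with $\int_P\chi=0$. We use the norms
\begin{align}
\norm{\alpha}&=\sup_x\,t^{-2}\rho(x)\,|\alpha|_{1,x} , \notag\\
\label{normeq}
\norm{(\beta,\chi)}&=\sup_x\,t^{-2}\rho(x)^2\bigl(|\beta|_{0,x}+|\chi|_{0,x}\bigr)+t^{-3}\sup_\Sigma\Bigl|\int_{P_\Sigma}\chi\Bigr| .
\end{align}
Since $b^1(P)=b^2(P)=0$, Hodge theory shows that
\[ \cald:\mathcal X\to\mathcal Y,\qquad \alpha\mapsto(d\alpha,\,d{*}\alpha) \]
is an isomorphism. By Stokes' theorem, the last term of $\norm{\cald\alpha}$ measures the integrals $\int_\Sigma*\alpha$.

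For $\iota_T$ we take $\rho=\max(t,|z|)$ on the necks, out to radius $r_0$, and $\rho=r_0$ elsewhere. The spheres are the waists $\Sigma_e$, with domains $P_e$. For small $t$ these data have geometry bounded by a constant that depends only on $K$ and the configuration.

\subsection{Hodge theory and gluing}

\begin{thm}
\label{hodgethm}
Given a configuration and $K$, there are $C$ and $t_1>0$ such that
\[ \norm\alpha\le C\norm{\cald\alpha} \]
for all $t<t_1$, all gluing trees $T$, all sizes satisfying \eqref{sizeeq} and all $\alpha\in\mathcal X$. The constants are uniform in compact smooth families of configurations.
\end{thm}

\begin{proof}
Otherwise there are $t_n\to0$, trees $T_n$ and forms $\alpha_n$ with $\norm{\alpha_n}=1$ and $\norm{\cald\alpha_n}\to0$. If the configuration varies, we may assume that it converges. The interior Schauder estimates for $d+d^*$ give
\[ \norm\alpha\le C\bigl(\norm{\cald\alpha}+\sup t^{-2}\rho|\alpha|\bigr) . \]
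So there are $c>0$ and points $x_n$ with $t_n^{-2}\rho_n|\alpha_n(x_n)|\ge c$, where $\rho_n=\rho(x_n)$.

Rescale the metric by $\rho_n^{-2}$, and consider the forms $t_n^{-2}\alpha_n$. In the new metric they have length at most $\rho_n/\rho$ everywhere and at least $c$ at $x_n$. They are locally bounded in $C^{1,1/2}$, and their images under $d$ and $d^*$ tend to zero locally uniformly. A subsequence therefore converges in $C^1_{loc}$ to a non-zero closed and coclosed form $\alpha$ on a limit space. Passing to a further subsequence, we are in one of three cases.

\emph{Case 1: $\rho_n$ is bounded away from zero.} The limit space is one of the $L_i$, rescaled and with finitely many points removed. Near each puncture $|\alpha|=O(r^{-1})$. On a punctured ball $\alpha=du$, where $u$ is harmonic and $u=O(|\log r|)$. As this is $o(r^{-1})$, the singularity is removable. Thus $\alpha$ is harmonic on $L_i$, and it vanishes because $b^1(L_i)=0$.

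\emph{Case 2: $\rho_n\to0$ and $\rho_n/t_n\to\infty$.} The limit space is $\bbr^3\setminus\{0\}$, and $|\alpha|\le r^{-1}$. As before, $\alpha=du$ for a harmonic function $u$ that extends over the origin. It grows at most logarithmically, so it is constant.

\emph{Case 3: $\rho_n/t_n$ is bounded.} The limit space is a rescaled Lawlor neck $N$, and $|\alpha|=O(r^{-1})$ on its ends. Before rescaling, the integral of $*\alpha_n$ over the waist was $o(t_n^3)$. Rescaling multiplies this by $t_n^{-2}\rho_n^{-1}$, so $*\alpha$ has integral zero over the waist of $N$, and hence over every homologous sphere.

Since $N$ is simply connected, $\alpha=du$ with $u$ harmonic and of at most logarithmic growth. The homogeneous harmonic functions on $\bbr^3\setminus\{0\}$ have integer degrees, and those of degree $0$ are constant. By the usual asymptotic expansion on a conical end \cite{LM}, on the two ends we have $u=c_\pm+O(r^{-1})$ and $|du|=O(r^{-2})$. Integrate by parts on $N\cap\{r\le s\}$. The constants $c_\pm$ contribute nothing to the boundary term, because $*du$ has integral zero on each boundary sphere. So the integral of $|du|^2$ over this region is $O(s^{-1})$, and $du=0$.

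Each case contradicts $\alpha\ne0$.
\end{proof}

The corresponding statement for a cylinder is simpler. We write $\sigma$ for the coordinate on $\bbr$.

\begin{lem}
\label{cyllem}
Give $S^2$ any Riemannian metric. Every $1$-form on $\bbr\times S^2$ with finite $C^{1,1/2}$ norm satisfies
\[ \norm\alpha_{C^{1,1/2}}\le C\Bigl(\norm{d\alpha}_{C^{0,1/2}}+\norm{d{*}\alpha}_{C^{0,1/2}}+\sup_\sigma\Bigl|\int_{\{\sigma\}\times S^2}*\alpha\Bigr|\Bigr) . \]
\end{lem}

\begin{proof}
If this failed, Schauder estimates and translation would produce a non-zero bounded closed and coclosed form $\alpha$ with $\int_{\{0\}\times S^2}*\alpha=0$. Then $\alpha=du$ with $u$ harmonic and of at most linear growth. Separation of variables gives $u=c_0+c_1\sigma$, and the vanishing of the integral gives $c_1=0$.
\end{proof}

\section{The perturbation}
\label{pertsec}

\subsection{A uniform existence result}

Let $\iota:P\to X$ have geometry bounded by $\Lambda$. Here $X$ need not be compact, provided that $\iota(P)$ lies in a fixed compact subset. We do not assume that $\iota$ is Lagrangian. For small $\alpha\in\mathcal X$ define
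\[ \iota_\alpha=\exp_\iota(-J_0\alpha^\sharp) , \]
using the exponential map of $g_0$. Given a Calabi--Yau structure $(\omega,\Omega)$ with $\int_P\iota^*\im\Omega=0$, let
\[ F(\alpha)=\bigl(\iota_\alpha^*\omega,\,-\iota_\alpha^*\im\Omega\bigr) . \]
This lies in $\mathcal Y$, because $\omega$ and $\Omega$ are closed. Define a function $f$ on $P$ by $\iota^*\re\Omega_0=f\,\mathrm{vol}_P$.

\begin{prop}
\label{pertprop}
For each $\Lambda$ there are $\epsilon_0>0$ and $C$ with the following property. Suppose that $\norm\alpha\le\Lambda\norm{\cald\alpha}$ for all $\alpha\in\mathcal X$, and that the three quantities
\[ \norm{(\omega,\Omega)-(\omega_0,\Omega_0)}_{C^3},\qquad \sup_x|f-1|_{1,x},\qquad \norm{F(0)} \]
are at most $\epsilon\le\epsilon_0$. Then there is an $\alpha$ with $\norm\alpha\le C\epsilon$ such that $\iota_\alpha$ is a special Lagrangian immersion of phase $0$. The constants are unchanged if $\Omega_0$ is multiplied by a unit complex number.
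\end{prop}

\begin{proof}
We claim that for small $\norm\alpha$ and all $\xi\in\mathcal X$,
\begin{equation}
\label{dereq}
\norm{DF_\alpha\xi-\cald\xi}\le C(\epsilon+\norm\alpha)\norm\xi .
\end{equation}
Let $V$ be the variation of $\iota_\alpha$ in the direction $\xi$. By Cartan's formula
\begin{equation}
\label{cartaneq}
DF_\alpha\xi=\bigl(d\,\iota_\alpha^*(V\hook\omega),\,-d\,\iota_\alpha^*(V\hook\im\Omega)\bigr) .
\end{equation}
At $\alpha=0$ we have $V=-J_0\xi^\sharp$. As $\Omega_0$ is of type $(3,0)$,
\begin{equation}
\label{primeq}
\iota^*(V\hook\omega_0)=\xi,\qquad -\iota^*(V\hook\im\Omega_0)=\xi^\sharp\hook\iota^*\re\Omega_0=f\,{*}\xi .
\end{equation}

Now rescale lengths by $\rho(x)^{-1}$. On $B_x$ the map $F$ becomes a smooth function of the $1$-jet of the displacement, with derivatives bounded in terms of $\Lambda$. The rescaled displacement has $C^{1,1/2}$ norm
\[ \rho(x)^{-1}|\alpha|_{1,x}\le(t/\rho(x))^2\norm\alpha\le\norm\alpha . \]
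Together with \eqref{cartaneq} and \eqref{primeq} this gives
\begin{equation}
\label{localeq}
|DF_\alpha\xi-\cald\xi|_{0,x}\le C(\epsilon+\norm\alpha)\,\rho(x)^{-1}|\xi|_{1,x} ,
\end{equation}
which is the required bound for the first term of the norm \eqref{normeq}.

For the second term we use Stokes' theorem. The integral over $P_\Sigma$ of the $3$-form part of $DF_\alpha\xi-\cald\xi$ is the integral over $\Sigma$ of $-\iota_\alpha^*(V\hook\im\Omega)-*\xi$. (This is clear for smooth $\alpha$ and $\xi$, and both sides are continuous in $C^1$.) By \eqref{primeq},
\begin{equation}
\label{pointeq}
|\iota_\alpha^*(V\hook\im\Omega)+*\xi|\le C(\epsilon+\norm\alpha)|\xi| .
\end{equation}
On $\Sigma$ we have $|\xi|\le t\norm\xi$, and $\Sigma$ has area at most $\Lambda t^2$. The integral is thus at most $Ct^3(\epsilon+\norm\alpha)\norm\xi$, which proves \eqref{dereq}.

For small $\epsilon_0$ it follows that $\alpha\mapsto\alpha-\cald^{-1}F(\alpha)$ is a contraction of the ball of radius $2\Lambda\epsilon$ in $\mathcal X$. Its fixed point solves $F(\alpha)=0$. The map $\iota_\alpha$ is $C^1$-close to $\iota$ at scale $\rho$, so it is an immersion with $\iota_\alpha^*\re\Omega>0$. The linearised equation has injective symbol, so $\alpha$ is smooth by elliptic regularity.
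\end{proof}

\subsection{Proof of theorem \ref{gluethm}}

We apply proposition \ref{pertprop} to $\iota_T$ and the structure $(\omega,e^{-i\theta}\Omega)$, which is within $O(t^3)$ of $(\omega_0,\Omega_0)$. The condition $\int_{P_T}\iota_T^*\im(e^{-i\theta}\Omega)=0$ holds by the choice of $\theta$, and theorem \ref{hodgethm} bounds $\cald^{-1}$. It remains to estimate $f-1$ and $F(0)$.

Outside the parts of the necks where $r\le2R$, the immersion $\iota_T$ is special Lagrangian for $(\omega_0,\Omega_0)$. In those parts there are two sources of error. The forms $\omega_0$ and $\Omega_0$ differ from the flat ones by $O(R)$, and the cut-off changes the tangent planes of $t_eN$ by $O(t^3R^{-3})=O(R)$. The same bounds hold in the scaled H\"older norms. Hence $\sup_x|f-1|_{1,x}=O(R)$, and the first term of $\norm{F(0)}$ is
\[ O\bigl(t^{-2}R^2\cdot R+t^{-2}\cdot t^3\bigr)=O(t^{1/4}) . \]
Since $t_e^3=\Phi_e$, proposition \ref{periodprop} shows that the second term is $O(t)$.

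So for small $t$ proposition \ref{pertprop} applies, and gives a solution with
\begin{equation}
\label{solneq}
\norm\alpha=O(t^{1/4}) .
\end{equation}
None of the constants depends on $T$. The coordinates and the necks can locally be chosen to vary smoothly with the configuration, so the constants are also uniform in compact families. \qed

\section{The quintic}
\label{quinticsec}

\subsection{Two real loci}

Let $X_0=\{z_0^5+\dots+z_4^5=0\}\subset\mathbb{CP}^4$. By the uniqueness of the Ricci-flat metric in a K\"ahler class, complex conjugation is an isometry. Its fixed set $L$ is special Lagrangian, and we normalise $\Omega_0$ so that $L$ has phase $0$. Taking fifth powers of the coordinates identifies $L$ with a hyperplane in $\rp^4$, so $L\cong\rp^3$.

Let $\zeta=e^{2\pi i/5}$. For $k\in(\bbz/5)^5$ the map $g_k=\diag(\zeta^{k_0},\dots,\zeta^{k_4})$ is an isometry of $X_0$, and it multiplies $\Omega_0$ by $\zeta^{\sum k_j}$. The submanifolds $g_kL$ and their intersections were studied in \cite{BDLR}.

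A point of $L$ lies on $g_kL$ exactly when $k_j$ takes a single value on its non-zero coordinates. Suppose that no value occurs more than twice among the $k_j$. Then $L\cap g_kL$ has one point for each pair of equal entries. Such a point is fixed by $g_k$. The remaining three coordinates give a chart in which $L=\bbr^3$ and $g_k$ is diagonal with non-real entries, so the intersection is transverse.

Let $g=g_{(0,0,1,1,3)}$ and $L'=gL$. Then $L'$ also has phase $0$, and it meets $L$ in the two points
\[ p=[1:-1:0:0:0],\qquad q=[0:0:1:-1:0] . \]

\begin{lem}
\label{fermatlem}
The point $p$ is a junction from $L$ to $L'$, and $q$ is a junction from $L'$ to $L$. The classes $[L]$ and $[L']$ are linearly independent in $H_3(X_0;\bbr)$.
\end{lem}

\begin{proof}
The derivative of $g$ at $p$ is unitary and has an eigenbasis in $T_pL$, which we can take to be oriented and orthonormal. The eigenvalues are $\zeta,\zeta$ and $\zeta^3=-e^{i\pi/5}$. So $(T_pL,T_pL')$ has the form \eqref{planeseq}, with angles $(\frac{2\pi}5,\frac{2\pi}5,\frac\pi5)$. At $q$ it is the derivative of $g^{-1}$ that has eigenvalues $\zeta,\zeta,\zeta^3$, so the same holds for $(T_qL',T_qL)$.

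The periods of $\Omega_0$ on $L$ and $L'$ are equal and non-zero, so it remains to show that $[L]\ne[L']$. Let $h=g_{(0,2,1,3,1)}$, so that $g^{-1}h=g_{(0,2,0,2,3)}$. Then $hL$ meets $L$ transversely in one point and $L'$ transversely in two points. The two intersection numbers have different parity.
\end{proof}

\subsection{The wall}

Let $X_s$ be the quintic defined by a polynomial $s$ near the Fermat polynomial. Identify the $X_s$ with $X_0$ by a smooth family of diffeomorphisms. We obtain a smooth family of Calabi--Yau structures $(\omega_s,\Omega_s)$, which we normalise so that $\int_L\Omega_s>0$.

The ratio $\tau(s)=\int_{L'}\Omega_s\big/\int_L\Omega_s$ is holomorphic in $s$, and equals $1$ at the Fermat point. Its derivative there is non-zero. Indeed, the residue $3$-form and its first derivatives in $s$ span $H^{3,0}\oplus H^{2,1}$ \cite{Gri}. If the derivative of $\tau$ vanished, the real class $[L']-[L]$ would annihilate this space and its conjugate, contradicting lemma \ref{fermatlem}. So
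\[ W=\{s:\im\tau(s)=0\} \]
is a smooth real hypersurface near the Fermat point.

By theorem \ref{mcleanthm}, $L$ and $L'$ deform to special Lagrangians for each $(\omega_s,\Omega_s)$. For $s\in W$ both have phase $0$. They still meet transversely in two points, which we continue to call $p$ and $q$. The sum of the angles at each point is a multiple of $\pi$ and varies continuously, so both points are still junctions.

For $s\in W$ we take the configuration consisting of the two double covers $S^3\to L$ and $S^3\to L'$, with all junctions that lie over $p$ and $q$. Each of the two spheres has two points over $p$ and two over $q$, and the deck transformation exchanges the points in each pair. Restricting $s$ to a closed ball in $W$ gives a compact family of configurations.

Now let $s\notin W$ be close to the Fermat point. We use the configuration at a nearest point $s'\in W$. Call its two spheres $\sfa$ and $\sfb$, where $\sfa$ is the one on which the period of $\Omega_s$ has the greater argument. Let $a,b$ be their homology classes and $Z_a,Z_b$ their periods. After exchanging the names $p$ and $q$ if necessary, the junctions from $\sfa$ to $\sfb$ lie over $p$, and those from $\sfb$ to $\sfa$ lie over $q$. Define $t>0$ by
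\[ t^3=\im(\bar Z_bZ_a) . \]
Then $t^3$ is comparable to $|s-s'|$, so $(\omega_s,\Omega_s)$ is within $O(t^3)$ of $(\omega_{s'},\Omega_{s'})$.

Consider a gluing tree with $m$ vertices of type $\sfa$ and $n$ of type $\sfb$, and let $\mu=m/(m+n)$. Give the vertices of type $\sfa$ the \emph{charge} $1-\mu$ and those of type $\sfb$ the charge $-\mu$, so that the total charge is zero. If $Q_e$ is the total charge of $T_e$, then \eqref{fluxeq} becomes
\begin{equation}
\label{chargeeq}
\Phi_e=\frac{m+n}{|mZ_a+nZ_b|}\;Q_e\,t^3 .
\end{equation}
The fraction is bounded above and below by positive constants independent of $m$, $n$ and $s$. To apply theorem \ref{gluethm}, we therefore only need trees for which all $Q_e$ lie in a fixed compact interval of positive numbers.

\subsection{A family of trees}

\begin{prop}
\label{treeprop}
Let $m\ge3$ be odd and $n\le m\le\frac54n$. There are at least $2^{m-3}$ gluing trees with $m$ vertices of type $\sfa$ and $n$ of type $\sfb$ such that $\frac13\le Q_e\le\frac76$ for every edge, and which are pairwise non-isomorphic even allowing deck transformations at the vertices.
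\end{prop}

\begin{proof}
We have $\frac12\le\mu\le\frac59$. Write $m=1+2k+2l$ and $n=1+2k+l$. Here $l=m-n$ and $k=(2n-m-1)/2$ are non-negative integers.

The tree has a directed spine
\[ \sfa\to(\sfb\to\sfa)\to\dots\to(\sfb\to\sfa)\to\sfb \]
with $k+l$ bracketed \emph{blocks}. In every block, attach a leaf of type $\sfa$ to the vertex $\sfb$ by an edge pointing towards the spine. In $k$ of the blocks, called \emph{long}, also attach a leaf of type $\sfb$ to the vertex $\sfa$ by an edge pointing away from the spine. The other $l$ blocks are \emph{short}. The numbers of vertices are then $m$ and $n$. Each vertex has at most two edges over $p$ and at most one over $q$, so the edges can be labelled with junctions as required.

For the edges to the attached leaves, $Q_e$ is $1-\mu$ or $\mu$. For the edges of the spine, $Q_e$ is the running total of the charge from the left. A long block has charge $2-4\mu\in[-\frac29,0]$, and a short block has charge $2-3\mu\in[\frac13,\frac12]$. The running total is $1-\mu$ before the first block and $\mu$ after the last.

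Order the blocks as follows. While both kinds remain, use a short block if the running total is at most $\frac23$, and a long block otherwise. This keeps the total in $[\frac49,\frac76]$. Once only one kind remains, the total moves monotonically to $\mu$, so it stays in that interval. On the edge inside a block, $Q_e$ differs from the preceding total by $1-2\mu\in[-\frac19,0]$. So $\frac13\le Q_e\le\frac76$ for all edges.

Deleting the vertices of valence one leaves a directed path with $m-1$ vertices, so any isomorphism between two of our trees is the identity on this path. At each of its $m-3$ inner vertices, the path uses one point over $p$ and one over $q$. Up to the deck transformation there are two ways to choose this pair of points, and the choices at different vertices are independent.
\end{proof}

\subsection{Proof of theorem \ref{quinticthm}}

By \eqref{chargeeq}, one value of $K$ serves for all the trees of proposition \ref{treeprop} and all $s$. Choose $U$ so small that $t<t_0$ throughout $U\setminus W$. For each tree $T$, theorem \ref{gluethm} gives a special Lagrangian immersion $j_T:P_T\to X_s$ in the class $ma+nb$. The manifold $P_T$ is a connected sum of $3$-spheres along a tree, so it is $S^3$. It remains to prove that the $j_T$ are generically injective and have distinct images.

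First we show that $j_T$ determines $T$. Let $B$ be the union of two small balls around $p$ and $q$, of radius independent of $t$. By \eqref{solneq}, away from smaller balls $j_T$ is $C^1$-close to the covering maps of the vertices. Hence $j_T^{-1}(X_s\setminus B)$ has one component for each vertex. Projection in a tubular neighbourhood of $L$ or $L'$ identifies this component with $S^3$ minus four balls, uniquely up to the deck transformation. Each component of $j_T^{-1}(B)$ is either a ball, or a neck joining two of the boundary spheres. Any diffeomorphism $\phi:P_T\to P_{T'}$ with $j_{T'}\circ\phi=j_T$ therefore induces an isomorphism $T\to T'$, up to deck transformations.

Now suppose that a non-empty open subset of $P_T$ has the same image as an open subset of $P_{T'}$. After shrinking the subsets we obtain an isometry between them for the induced metrics. Both manifolds are compact, simply connected and real analytic, so it extends to a global isometry $\phi$ \cite[Chapter VI, \S 6]{KN}. By analyticity $j_{T'}\circ\phi=j_T$.

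If $j_T$ and $j_{T'}$ have the same image, then such open subsets exist by Baire's theorem, so $T\cong T'$. If $j_T$ is not generically injective, the same argument gives a diffeomorphism $\phi\ne\mathrm{id}$ of $P_T$ with $j_T\circ\phi=j_T$. The induced automorphism of $T$ fixes each vertex of the path in the proof of proposition \ref{treeprop}. Such a vertex has exactly one edge over $q$, so the deck transformation there is trivial. Thus $\phi$ is the identity on an open set, and hence everywhere. This contradiction completes the proof. \qed

\section{Embedded examples}
\label{bvsec}

We finish by proving theorem \ref{bvthm}.

Let $S$ be the K3 surface $w^2=x_0^6+x_1^6+x_2^6$, a double cover of $\mathbb{CP}^2$ with covering involution $\kappa$. Let $\omega_S$ be the Ricci-flat K\"ahler form in the pull-back of the hyperplane class. The real locus $\Sigma\subset S$ is the connected double cover of $\rp^2$. So it is a $2$-sphere, disjoint from the ramification curve, on which $\kappa$ acts as the antipodal map. It is special Lagrangian, and we normalise the holomorphic $2$-form $\eta$ so that it restricts to the area form of $\Sigma$. Let $A$ be the area of $\Sigma$. Note that $\kappa^*\eta=-\eta$.

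Let $E=\bbc/\bbz[i]$, and let $X$ be the blow-up of $(E\times S)/(-1,\kappa)$ along its singular curves. This is a simply connected Calabi--Yau threefold \cite{Bor,Voi}, with holomorphic volume form $\Omega=dz\wedge\eta$. Write $\omega_0$ for the product orbifold K\"ahler form and $Y$ for the exceptional divisor. The class $[\omega_0]-\delta[Y]$ is K\"ahler for small $\delta>0$. As $\delta\to0$, its Ricci-flat representative converges to $\omega_0$ smoothly on compact subsets of $X\setminus Y$ \cite{Tos,RZ}.

Fix a $\kappa$-invariant neighbourhood $O$ of $\Sigma$ whose closure misses the ramification curve. Given $\epsilon>0$, we can choose $\delta$ and rescale the Ricci-flat form slightly to get a Calabi--Yau structure $(\omega,\Omega)$ on $X$ that is within $\epsilon$ of $(\omega_0,\Omega)$ in $C^3$ on the image of $E\times O$. We show that it has the stated property if $\epsilon$ is small. All constants below are independent of $\gamma$.

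\subsection{Existence}

Let $\gamma\in\bbz[i]$ be primitive and $\theta=\arg\gamma$. Then
\[ P_\gamma=\bigl((\bbr\gamma/\bbz\gamma)\times\Sigma\bigr)/(-1,\kappa)\;\cong\;\rp^3\#\rp^3 \]
is special Lagrangian of phase $\theta$ for $(\omega_0,\Omega)$. Its period is $\frac12A\gamma$, so the classes $[P_\gamma]$ are distinct.

Let $\sigma=\re(e^{-i\theta}z)$. Take $t=1$ and $\rho=1$, and use the separating spheres $\{\sigma\}\times\Sigma$ for $0<\sigma<\frac12|\gamma|$. These data have uniformly bounded geometry. Applying lemma \ref{cyllem} on the universal cover $\bbr\times\Sigma$ gives a uniform bound on $\cald^{-1}$. For the structure $(\omega,e^{-i\theta}\Omega)$ we have $f=1$ and $F(0)=(\omega|_{P_\gamma},0)$, which has norm $O(\epsilon)$. So proposition \ref{pertprop} perturbs every $P_\gamma$ to an immersed special Lagrangian of phase $\theta$, by a $1$-form of norm $O(\epsilon)$.

\subsection{Embeddedness}

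The preimage of this special Lagrangian in $\bbc\times O$ is a union of \emph{strands}. There is one strand for each number $c=\im(e^{-i\theta}\lambda)$ with $\lambda\in\bbz[i]$. It is the translate by $\lambda$ of the strand with $c=0$, and is an embedded graph over $\ell_c\times\Sigma$, where $\ell_c$ is the line $\im(e^{-i\theta}z)=c$. We must show that different strands are disjoint.

The $2$-form $\Gamma=\im(e^{-i\theta}z\,\eta)$ is a primitive of $\im(e^{-i\theta}\Omega)$. Its integral over a cross-section of a strand therefore does not depend on the cross-section. For $c=0$ the integral vanishes, since $(-1,\kappa)$ preserves $\Gamma$ and reverses the orientation of the cross-section $\sigma=0$. Translation by $\lambda$ adds $\im(e^{-i\theta}\lambda\eta)$ to $\Gamma$. So the integral for the strand $c$ is exactly $cA$.

Suppose that two strands $c\ne c'$ meet. Then $c-c'=O(\epsilon)$. Since $g_0$ is a product metric, both strands are graphs over $\ell_{c'}\times\Sigma$, of $1$-forms $\alpha$ and $\alpha'$ of norm $O(\epsilon)$. The difference $\xi=\alpha-\alpha'$ must vanish somewhere.

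Both forms solve $F=0$. Integrating \eqref{localeq} along the segment from $\alpha'$ to $\alpha$ gives
\[ \norm{d\xi}_{C^{0,1/2}}+\norm{d{*}\xi}_{C^{0,1/2}}=O(\epsilon\norm\xi) . \]
Along the same segment, the derivative of the integral of $\Gamma$ over a cross-section is the integral of $V\hook\im(e^{-i\theta}\Omega)$. So \eqref{pointeq} gives
\[ (c-c')A=-\int_{\{\sigma\}\times\Sigma}*\xi+O(\epsilon\norm\xi)\qquad\text{for all }\sigma . \]
The form $d\sigma$ is harmonic, and $*d\sigma$ has integral $A$ over each cross-section. Lemma \ref{cyllem} therefore yields
\[ \norm{\xi+(c-c')\,d\sigma}\le C\epsilon\norm\xi . \]
For small $\epsilon$ this implies $\norm{\xi+(c-c')\,d\sigma}\le\frac12|c-c'|$. Then $\xi$ vanishes nowhere, which is a contradiction. The strands are thus disjoint, and theorem \ref{bvthm} follows. \qed

\begin{thebibliography}{99}

\bibitem{AFL} J.~S. Athreya, Y.-W. Fan and H.~Lee, \emph{Counting special Lagrangian classes and semistable Mukai vectors for K3 surfaces}, Geom. Dedicata 217 (2023).

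\bibitem{Bor} C.~Borcea, \emph{K3 surfaces with involution and mirror pairs of Calabi--Yau manifolds}, in Mirror Symmetry II, Amer. Math. Soc., 1997.

\bibitem{BDLR} I.~Brunner, M.~R. Douglas, A.~Lawrence and C.~R\"omelsberger, \emph{D-branes on the quintic}, J. High Energy Phys. 08 (2000), 015.

\bibitem{But} A.~Butscher, \emph{Regularizing a singular special Lagrangian variety}, Comm. Anal. Geom. 12 (2004).

\bibitem{CL} S.-K. Chiu and Y.-S. Lin, \emph{Special Lagrangian submanifolds in K3-fibered Calabi--Yau 3-folds}, preprint, 2024.

\bibitem{Den} F.~Denef, \emph{Quantum quivers and Hall/hole halos}, J. High Energy Phys. 10 (2002), 023.

\bibitem{DHKK} G.~Dimitrov, F.~Haiden, L.~Katzarkov and M.~Kontsevich, \emph{Dynamical systems and categories}, Contemp. Math. 621 (2014).

\bibitem{DPW} S.~Dwivedi, D.~Platt and T.~Walpuski, \emph{Associative submanifolds in Joyce's generalised Kummer constructions}, Comm. Math. Phys. 401 (2023); arXiv:2202.00522.

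\bibitem{GLMMN} D.~Galakhov, P.~Longhi, T.~Mainiero, G.~W. Moore and A.~Neitzke, \emph{Wild wall crossing and BPS giants}, J. High Energy Phys. 11 (2013), 046.

\bibitem{Gol} E.~Goldstein, \emph{Calibrated fibrations}, Comm. Anal. Geom. 10 (2002).

\bibitem{Gri} P.~A. Griffiths, \emph{On the periods of certain rational integrals I, II}, Ann. of Math. 90 (1969).

\bibitem{HL} R.~Harvey and H.~B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982).

\bibitem{HS} H.-J. Hein and S.~Sun, \emph{Calabi--Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES 126 (2017).

\bibitem{Jcount} D.~D. Joyce, \emph{On counting special Lagrangian homology 3-spheres}, Contemp. Math. 314 (2002).

\bibitem{JV} D.~D. Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities V. Survey and applications}, J. Differential Geom. 63 (2003).

\bibitem{Jbook} D.~D. Joyce, \emph{Riemannian holonomy groups and calibrated geometry}, Oxford University Press, 2007.

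\bibitem{Jconj} D.~D. Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. 2 (2015).

\bibitem{Kap} N.~Kapouleas, \emph{Complete constant mean curvature surfaces in Euclidean three-space}, Ann. of Math. 131 (1990).

\bibitem{KN} S.~Kobayashi and K.~Nomizu, \emph{Foundations of differential geometry}, vol.~I, Interscience, 1963.

\bibitem{Law} G.~Lawlor, \emph{The angle criterion}, Invent. Math. 95 (1989).

\bibitem{Lee} Y.-I. Lee, \emph{Embedded special Lagrangian submanifolds in Calabi--Yau manifolds}, Comm. Anal. Geom. 11 (2003).

\bibitem{LM} R.~B. Lockhart and R.~C. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).

\bibitem{McL} R.~C. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. 6 (1998).

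\bibitem{Nor} J.~Nordstr\"om, \emph{Deformations of glued $G_2$-manifolds}, Comm. Anal. Geom. 17 (2009); arXiv:0809.4055.

\bibitem{RZ} W.-D. Ruan and Y.~Zhang, \emph{Convergence of Calabi--Yau manifolds}, Adv. Math. 228 (2011).

\bibitem{TY} R.~P. Thomas and S.-T. Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. 10 (2002).

\bibitem{Tos} V.~Tosatti, \emph{Limits of Calabi--Yau metrics when the K\"ahler class degenerates}, J. Eur. Math. Soc. 11 (2009).

\bibitem{Voi} C.~Voisin, \emph{Miroirs et involutions sur les surfaces K3}, Ast\'erisque 218 (1993).

\bibitem{Wei} T.~Weist, \emph{Localization in quiver moduli spaces}, Represent. Theory 17 (2013).

\end{thebibliography}

\end{document}
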